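# The limits of subtype entailment for higher-order session types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Subtyping between recursive higher-order session types is decidable, and it coincides with a behavioural preorder on contracts. Type inference and polymorphism need more: one must know whether some inequalities between types with unknown parts entail another. We prove that this entailment problem is undecidable, and that satisfiability has no primitive recursive algorithm. We then prove that entailment becomes decidable once a least and a greatest type are added. This holds for non-structural subtyping over every finite signature, with any number of constructors and any variances, over finite, regular or infinite types. It also covers subsumption between constrained type schemes. The proof shortens counterexamples by means of a well-quasi-order on trees with data.

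## 1. Introduction

This paper asks how far one can reason mechanically about session types with unknown parts. Bernardi and Hennessy [BH16] gave the subtyping of Gay and Hole [GH05] an exact behavioural meaning: $S\le T$ holds precisely when every peer that complies with the contract of $S$ complies with that of $T$. Their theorem covers recursion and delegation, and it makes the behavioural preorder decidable. It concerns closed types.

**Open types:** A generic component, such as a broker that passes on a session without inspecting it, has no single closed type. It is described by a type with unknowns, together with a conjunction $\varphi$ of inequalities. Three questions arise.

- Type inference asks whether $\varphi$ is *satisfiable*.
- Checking a replacement under assumptions asks whether $\varphi$ *entails* an inequality.
- Checking a component against a polymorphic signature asks for an *existential entailment* $\varphi\models\exists\vec\beta.\psi$.

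**Example 1.1.** The inequalities $X\le{?[\mathsf{end}]}X$ and ${?[\mathsf{end}]}Y\le Y$ entail $X\le Y$, because the type $\mu Z.{?[\mathsf{end}]}Z$ lies between $X$ and $Y$. The inequality $X\le\&\langle l:\mathsf{end}\rangle$ entails its own converse, because a branch type must offer at least one label.

**Session types:** The second phenomenon in this example lets constraints simulate a queue. We use it to prove:

> Entailment between session types is undecidable (Theorem 3.3), and satisfiability has no primitive recursive decision procedure (Theorem 3.4).

These results concern ordinary regular types and synchronous subtyping. By [BH16] they hold equally for the behavioural preorder on higher-order contracts.

**Non-structural subtyping:** Adding a least type $\bot$ and a greatest type $\top$ places session types in a lattice, without changing the order between them. The result is an instance of *non-structural subtyping* [AC93].

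The decidability of entailment and subsumption for such orders was raised in 1996 [Pot96, TS96]. For one covariant constructor, entailment reduces to a problem about words [NP03], for which Sato has recently given an algorithm (see [Kaz26]). Session types need several constructors, as does any language with both functions and pairs. To our knowledge no algorithm was known in that case, even for plain entailment. Our main theorem is:

> For every finite signature of pairwise incomparable constructors, extended with $\bot$ and $\top$, existential entailment is decidable over finite, over regular and over arbitrary types (Theorem 4.10).

**Several constructors:** A counterexample to an entailment is described by two paths through types. With one constructor, a contradiction can arise only at the end of a path, so it suffices to control where the suffixes of a path reoccur. With several, a contradiction can follow any two occurrences of any factor.

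To control all these repetitions, we cut a shortest counterexample at the occurrences of a chosen factor, and record in a tree how the pieces overlap. If the tree of a rare factor embeds in the tree of a more frequent one, the pieces can be rearranged into a shorter counterexample. The embeddings form a well-quasi-order, and this gives a computable bound on the length.

**Paper structure:** Section 2 recalls session types, and Section 3 proves the negative results. Section 4 introduces the lattice and reduces entailment to a problem about runs of automata, which Section 5 decides. Section 6 discusses related work. The appendix contains a standard construction of solutions.

## 2. Session types

We use the language of [BH16]:
$$S,T ::= \mathsf{end}\mid{?[M]}S\mid{![M]}S\mid\&\langle l_i:S_i\rangle_{i\in I}\mid\oplus\langle l_i:S_i\rangle_{i\in I}\mid\mu Z.S\mid Z .$$
A message type $M$ is a term of this grammar or a base type. The sets $I$ are finite and non-empty, labels are distinct, and recursion is guarded. A *session type* is a closed term, which we identify with the regular tree obtained by unfolding it.

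**Definition 2.1 [Subtyping].** Subtyping is the greatest relation $\le$ such that $S\le T$ implies one of the following:

1. $S=T=\mathsf{end}$;
2. $S={?[M]}S'$ and $T={?[M']}T'$, with $M\le M'$ and $S'\le T'$;
3. $S={![M]}S'$ and $T={![M']}T'$, with $M'\le M$ and $S'\le T'$;
4. both are $\&$-types, and every label of $S$ is a label of $T$;
5. both are $\oplus$-types, and every label of $T$ is a label of $S$.

In the last two cases the continuations of each common label must be related. Base types are compared by a given preorder, and are unrelated to session types.

**Definition 2.2 [Entailment].** A *constraint* is a finite conjunction of inequalities between terms, whose free variables are its *unknowns*. A *solution* assigns types to the unknowns so that all the inequalities hold.

We write $\varphi\models\exists\vec\beta.\psi$ if every solution of $\varphi$ extends to a solution of $\psi$ by a choice of the fresh unknowns $\vec\beta$. The other unknowns of $\psi$ are called *shared*, and we may assume that they occur in $\varphi$. Plain *entailment* is the case where $\vec\beta$ is empty.

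This includes subsumption. The scheme $\forall\vec\beta[\psi].T$ is at least as general as $\forall\vec\alpha[\varphi].S$ when $\varphi\models\exists\vec\beta.(\psi\wedge T\le S)$.

The translation $\mathcal M$ of [BH16, Section 4] is a compositional bijection from session types to contracts. It is proved there that $S\le T$ if and only if $\mathcal M(S)$ is below $\mathcal M(T)$ in the peer subcontract preorder. The results of the next section therefore transfer directly to that preorder.

## 3. Entailment between session types

We first represent languages by types, and then show that constraints can append a letter to the words of a language.

### 3.1. Languages as types

Fix an alphabet $A=\{a_1,\dots,a_k\}$, and write $\prod_a S_a$ for ${?[S_{a_1}]}\cdots{?[S_{a_k}]}\mathsf{end}$. Let $E_0=\mathsf{end}$ and $E_1={?[\mathsf{end}]}\mathsf{end}$. Each of these two types is comparable only with itself.

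For $i_1,i_2,i_3\in\{0,1\}$ and $j:A\to\{0,1\}$, let $R(i_1,i_2,i_3,j)$ be
$$\mu Z.\prod_a\oplus\langle \mathsf{stop}:E_{i_1},\mathsf{go}:\&\langle \mathsf{stop}:E_{i_2},\mathsf{go}:\oplus\langle \mathsf{stop}:E_{i_3},\mathsf{go}:\&\langle \mathsf{stop}:E_{j(a)},\mathsf{go}:Z\rangle\rangle\rangle\rangle .$$
A word determines a path in this tree: for each letter, enter its component and follow $\mathsf{go}$ four times. The last four nodes carrying labels on the path of a non-empty word are its *gates* 1 to 4. We need
$$R_0=R(0,0,0,0),\quad R_1=R(1,0,1,0),\quad R_2=R(1,1,1,1),\quad R_3^b=R(0,1,0,\chi_b),$$
where $\chi_b(a)=1$ only for $a=b$.

Let $N\subseteq A^*$ contain $\varepsilon$. The tree $[N]$ is obtained from $R_0$ by erasing $\mathsf{stop}$ at every gate 2, and at gate 4 of every non-empty word in $N$. It is regular exactly when $N$ is.

**Lemma 3.1.**

1. $[N']\le[N]$ if and only if $N\subseteq N'$.
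2. $[A^*]\le S\le[\{\varepsilon\}]$ if and only if $S=[N]$ for some $N$.
3. For each $a\in A$ there is a term $D_a(X)$ such that $D_a([N'])\le[N]$ if and only if $a^{-1}N\subseteq N'$.

*Proof.* The trees $[N]$ differ only in the label $\mathsf{stop}$ at gates 4, which are $\&$-nodes. This gives (1). The two bounds in (2) fix everything except the presence of these labels, whose continuations must be $E_0$.

For (3), take $[A^*]$ and replace the subtree at the end of the path of $a$ by $X$. Then $D_a([N'])$ represents $\{\varepsilon\}\cup aN'\cup(A\setminus\{a\})A^*$, and (1) applies. ∎

Let $\mathit{Push}_b(F,F')$ be the following constraint, in which $W,X,V,Y$ are fresh:
$$W\le F,\quad W\le X,\quad R_1\le X,\quad V\le X,\quad V\le R_2,\quad V\le Y,\quad R_3^b\le Y,\quad F'\le Y .$$
We say that $N$ *holds* a word if it contains all its prefixes.

**Lemma 3.2.** Let $N$ and $N'$ be regular.

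1. If $\mathit{Push}_b([N],[N'])$ has a solution and $N$ holds $u$, then $ub\in N'$.
2. If $N$ is prefix-closed and $Nb\subseteq N'$, then $\mathit{Push}_b([N],[N'])$ has a solution.

*Proof.* (1) Consider the path from the root to gate 4 of $ub$. We show in turn that $W,X,V,Y$ contain it, each time by induction along the path. Input nodes are preserved by subtyping, so only the gates matter.

- At an $\oplus$-gate, $W\le[N]$ gives $W$ both labels, with $\mathsf{stop}:E_0$. At each $\&$-gate before the last, $[N]$ offers only $\mathsf{go}$. Since $W$ must offer something, it offers $\mathsf{go}$.
- At an $\&$-gate, $R_1\le X$ gives $X$ both labels, with $\mathsf{stop}:E_0$. At an $\oplus$-gate, $X$ can only have $\mathsf{go}$ or $\mathsf{stop}:E_1$. The latter contradicts $W\le X$.
- At an $\oplus$-gate, $V\le R_2$ gives $V$ both labels, with $\mathsf{stop}:E_1$. At an $\&$-gate, $V$ can only have $\mathsf{go}$ or $\mathsf{stop}:E_1$. The latter contradicts $V\le X$.
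- At an $\&$-gate, $R_3^b\le Y$ gives $Y$ both labels. At an $\oplus$-gate, $Y$ can only have $\mathsf{go}$ or $\mathsf{stop}:E_0$. The latter contradicts $V\le Y$.

So $Y$ has $\mathsf{stop}:E_1$ at gate 4 of $ub$. As $[N']\le Y$, the tree $[N']$ cannot have $\mathsf{stop}:E_0$ there. Hence $ub\in N'$.

(2) Let $\partial=NA\setminus N$. We obtain $W$ and $V$ by keeping one label at each $\&$-gate of a tree, and $X$ and $Y$ by keeping one label at each $\oplus$-gate. The label kept is $\mathsf{go}$, with these exceptions:

| Type | Obtained from | Keeps $\mathsf{stop}$ at |
|---|---|---|
| $W$ | $R_0$ | gate 4 of the words in $\partial$ |
| $X$ | $R_1$ | gate 1 of the words in $\partial A$ |
| $V$ | $R_2$ | gate 2 of the words in $\partial A$ |
| $Y$ | $R_3^b$ | gate 3 of the words in $\partial A$ |

These trees are regular, and all the required inclusions between sets of labels hold. The bounds by $R_1,R_2,R_3^b$ and $W\le[N]$ are immediate. For the other inequalities we compare leaves at the gates where both sides have $\mathsf{stop}$.

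For $W\le X$ these are the gates 4 of $\partial$, with leaves $E_0$. For $V\le X$ and $V\le Y$ they are the gates 1 and 2 of $\partial A$ respectively, with leaves $E_1$. For $[N']\le Y$ they are the gates 3 of $\partial A$, with leaves $E_0$, and the gates 4 of $NA\setminus N'$. No word of $NA\setminus N'$ ends in $b$, so both leaves are again $E_0$. ∎

### 3.2. Simulating a queue

By Lemma 3.1 we may write constraints whose unknowns are regular languages containing $\varepsilon$. We may use regular constants, inclusions, and conditions $a^{-1}N\subseteq N'$.

Write $N\rhd_b N'$ for the conjunction of $N\subseteq N'$ and $\mathit{Push}_b([N],[N'])$. If $N\rhd_bN'$ and $N$ holds $u$, then $N'$ holds $ub$. If $a^{-1}N\subseteq N'$ and $N$ holds $au$, then $N'$ holds $u$.

**Theorem 3.3.** It is undecidable whether $\varphi\models X\le Y$ over session types.

*Proof.* We reduce from Post's correspondence problem: given morphisms $h_1,h_2:\Gamma^*\to\Delta^*$, is there $u\ne\varepsilon$ with $h_1(u)=h_2(u)$? Let $\preceq$ be the scattered subword order, and put
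$$\mathcal R=\{(u,v)\mid h_1(u)\not\preceq h_2(v)\text{ or }h_2(u)\not\preceq h_1(v)\}.$$
Then $(u,u)\notin\mathcal R$ exactly when $h_1(u)=h_2(u)$. Also, $\mathcal R$ is closed under replacing $v$ by a subword.

The relation $\not\preceq$ is rational, as used in [KS15]. Indeed, by greedy matching, $p\not\preceq p'$ if and only if $p$ has a prefix $d_1\cdots d_nd$ such that
$$p'\in(\Delta\setminus d_1)^*d_1\cdots(\Delta\setminus d_n)^*d_n(\Delta\setminus d)^* .$$
Rational relations are closed under inverse morphisms and unions. So $\mathcal R$ is accepted by a finite transducer in which each transition either reads or writes one letter.

Let $A=\Gamma\cup\{\#\}$, and let $\varphi$ consist of:

- $\Gamma^*\subseteq N_{\rm in}\subseteq\Gamma^*\cup\Gamma^*\#$, and $N_{\rm in}\subseteq N_q$ for each initial state $q$;
- $a^{-1}N_q\subseteq N_{q'}$ for each transition from $q$ to $q'$ that reads $a$;
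- $N_q\rhd_bN_{q'}$ for each transition from $q$ to $q'$ that writes $b$;
- $\#^{-1}N_q\subseteq N_{\rm fin}$ for each final state $q$;
- $N_{\rm fin}\rhd_\#N_{\rm out}$ and $\Gamma^*\subseteq N_{\rm out}$.

We show that $\varphi$ entails $N_{\rm in}\subseteq N_{\rm out}$ if and only if the instance has no solution.

Suppose it has none, and take a solution of $\varphi$ with $u\#\in N_{\rm in}$. It suffices to show that $N_{\rm fin}$ holds $u$, which is trivial for $u=\varepsilon$. Otherwise the transducer accepts $(u,u)$. At each stage of this computation, $N_q$ holds $u''\#v$, where $q$ is the state, $u''$ the unread input and $v$ the output so far. At the end $N_q$ holds $\#u$, so $N_{\rm fin}$ holds $u$.

Suppose instead that $u$ solves the instance. Let $N_q$ consist of $\Gamma^*$ and all words $u''\#v$ such that $u=u'u''$ and some computation from an initial state to $q$ reads $u'$ and writes a word with subword $v$. Put
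$$N_{\rm in}=\Gamma^*\cup\{u\#\},\qquad N_{\rm fin}=\{\varepsilon\}\cup\{v\mid(u,v)\in\mathcal R\},\qquad N_{\rm out}=\Gamma^*\cup N_{\rm fin}\# .$$
These languages are regular and prefix-closed, so by Lemma 3.2(2) they extend to a solution of $\varphi$. But $u\#\in N_{\rm in}\setminus N_{\rm out}$. ∎

A *lossy channel system* is a finite automaton with a FIFO channel over an alphabet $\Gamma$, from which letters may vanish at any time. No primitive recursive algorithm decides whether a state $q_f$ is reachable from a state $q_0$ with empty channel [Sch02].

**Theorem 3.4.** Satisfiability of constraints over session types has no primitive recursive decision procedure.

*Proof.* Translate the transitions of a lossy channel system as in the previous proof. Add $\{\varepsilon,\#\}\subseteq N_{q_0}$ and $N_{q_f}\subseteq\Gamma^*$. For every state $q$ add $N_q\rhd_\#N'_q$ and $\#^{-1}N'_q\subseteq N_q$. These last conditions ensure that if $N_q$ holds $\#v$ then it holds $v\#$.

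Suppose $q_f$ is reachable. We may assume that letters are lost only at the moment they are written, which is covered by the inclusion in $\rhd_b$. In any solution, each configuration $(q,w)$ of the run then has a factorisation $w=uv$ such that $N_q$ holds $u\#v$. This contradicts $N_{q_f}\subseteq\Gamma^*$.

If $q_f$ is unreachable, take $N_q=\Gamma^*\cup\{u\#v\mid(q,uv)\text{ is reachable}\}$ and $N'_q=N_q\cup N_q\#$. Each $N_q$ is closed under subwords, so it is prefix-closed, and regular by Higman's lemma. Lemma 3.2(2) gives a solution. The reduction is primitive recursive. ∎

## 4. A lattice of types

### 4.1. Non-structural subtyping

A *signature* $\Sigma$ is a finite non-empty set of constructors, each argument of which is covariant or contravariant. In this section a *type* is a possibly infinite tree over $\Sigma$ and the constants $\bot,\top$. We fix a domain $\mathcal D$, consisting of the finite types, the regular types, or all types.

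The root symbol of $t$ is its *head* $\mathrm{hd}(t)$. Heads are ordered by $\bot<f<\top$ for $f\in\Sigma$, and distinct constructors are incomparable. The *mirror* $\bar t$ of a type or head exchanges $\bot$ and $\top$ throughout.

A *step* is a pair $a=(f,i)$ of a constructor and one of its argument positions. For $t=f(t_1,\dots,t_n)$, let $t\cdot a$ be $t_i$ if that position is covariant and $\bar t_i$ otherwise. For other heads $t\cdot a$ is undefined. This notation extends to words of steps.

**Definition 4.1 [Non-structural subtyping].** Let $t\le t'$ if $\mathrm{hd}(t\cdot w)\le\mathrm{hd}(t'\cdot w)$ whenever both sides are defined.

This is the usual partial order on recursive types [AC93], and the mirror reverses it. Constraints are now built from finite terms, and their unknowns range over $\mathcal D$. Over regular or arbitrary types, a guarded $\mu$-term can be replaced by an unknown and its defining equation.

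**Example 4.2 [Completing session types].** Fix finite sets of labels and base types. Take the constructors $\mathsf{end}$, binary $?$ and $!$, constructors $\&$ and $\oplus$ with one argument per label, and $\mathsf{base}$ with one argument per base type. Only the message of $!$ is contravariant.

Translate a session type by putting $\bot$ at the missing labels of each $\&$, and $\top$ at the missing labels of each $\oplus$. Translate a base type $\mathsf t$ into $\mathsf{base}$, with $\top$ at the base types below $\mathsf t$ and $\bot$ elsewhere.

No translated type is $\bot$ or $\top$, so on translated types Definitions 2.1 and 4.1 impose the same conditions at each node. The translation is thus a compositional order embedding. Entailment in this lattice therefore implies entailment between session types over the chosen labels and base types. The converse fails for the second entailment of Example 1.1, as $X=\bot$ shows.

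### 4.2. Conflicts

By naming subterms we make a constraint $\varphi$ *flat*. It then consists of inequalities $\alpha\le\beta$ between unknowns and of definitions $\alpha=c(\alpha_1,\dots,\alpha_n)$, where $c$ is a head, with at most one definition per unknown.

A *literal* is an unknown $\alpha$, of positive sign, or its formal mirror $\bar\alpha$, of negative sign. A solution $s$ extends to literals by $s(\bar\alpha)=\overline{s(\alpha)}$. If $\alpha$ has a definition, both its literals are *defined*. Their heads, and the literals $\alpha\cdot a$ and $\bar\alpha\cdot a=\overline{\alpha\cdot a}$, are read off the definition.

Let $\sqsubseteq$ be the least preorder on literals such that:

- $\alpha\sqsubseteq\beta$ and $\bar\beta\sqsubseteq\bar\alpha$ for each inequality $\alpha\le\beta$ of $\varphi$;
- $m\sqsubseteq m'$ implies $m\cdot a\sqsubseteq m'\cdot a$ whenever both are defined.

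Write $\ell\overset{\varepsilon}{\Rightarrow}m$ if $\ell\sqsubseteq m$. Write $\ell\overset{wa}{\Rightarrow}m$ if $\ell\overset{w}{\Rightarrow}k$ and $k\cdot a\sqsubseteq m$ for some $k$. The mirror reverses $\sqsubseteq$. If $\ell\overset{w}{\Rightarrow}m$, then $\ell$ and $w$ determine the sign of $m$.

For $c\in\Sigma\cup\{\top\}$, let $\langle w,c\rangle$ be the least type $t$ with $\mathrm{hd}(t\cdot w)=c$. Every step that leaves the path $w$ leads to $\bot$. Two heads $c,c'$ *clash* if $c\not\le\overline{c'}$. So two heads other than $\bot$ clash unless they are the same constructor.

A *bound* is a pair $(t,\ell)$, which $s$ satisfies if $t\le s(\ell)$. A defined literal $m$ with head $c\neq\bot$ has the *head bound* $(\langle\varepsilon,c\rangle,m)$, which every solution satisfies.

**Definition 4.3 [Conflict].** A *conflict* of a set $B$ of bounds in $\varphi$ consists of two bounds $(t,\ell)$ and $(t',\ell')$, a literal $m$, and words $\pi,\pi',y$ such that
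$$\ell\overset{\pi}{\Rightarrow}m,\qquad\ell'\overset{\pi'}{\Rightarrow}\bar m,\qquad \mathrm{hd}(t\cdot\pi y)\text{ and }\mathrm{hd}(t'\cdot\pi'y)\text{ are defined and clash.}$$
Each of the two bounds is in $B$ or is a head bound, and they may be equal.

The next lemma adapts a standard construction, and is proved in Appendix A.

**Lemma 4.4.** It is decidable whether $\varphi$ has a solution in $\mathcal D$. Suppose it has, and let $B$ be a finite set of bounds with types in $\mathcal D$. Then some solution in $\mathcal D$ satisfies $B$ if and only if $B$ has no conflict in $\varphi$.

### 4.3. Witnesses

Consider an instance $\varphi\models\exists\vec\beta.\psi$. We may assume that $\varphi$ and $\psi$ are flat, and by Lemma 4.4 that each has a solution in $\mathcal D$. Each has its own definitions and its own relation $\Rightarrow$.

For every defined literal $m$ of $\psi$ with head $c\ne\bot$, introduce a fresh shared unknown, and let $d_m$ be its literal with the sign of $m$. Add $d_m\le m$ to $\psi$, written as an inequality between unknowns. Add definitions to $\varphi$ that force $d_m=\langle\varepsilon,c\rangle$. This does not affect the answer.

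A *probe* $(w,c,\ell)$, with $c\ne\bot$, stands for the bound $(\langle w,c\rangle,\ell)$.

**Definition 4.5 [Witness].** A *witness* is a pair of probes $(w_e,c_e,\ell_e)$, $e=1,2$, on shared literals such that:

- **(W1)** $c_1$ and $c_2$ clash, and $w_1=\pi_1z$, $w_2=\pi_2z$, where $\ell_1\overset{\pi_1}{\Rightarrow}m$ and $\ell_2\overset{\pi_2}{\Rightarrow}\bar m$ in $\psi$ for some $m$;
- **(W2)** the two probes have no conflict in $\varphi$.

**Lemma 4.6.** The entailment fails if and only if there is a witness.

*Proof.* Let $s$ be a solution of $\varphi$ with no extension. The bounds $(s(\ell),\ell)$, for the shared literals $\ell$, fix the values of the shared unknowns. By Lemma 4.4 they have a conflict in $\psi$. In this conflict we may replace the head bound of a literal $k$ by $(s(d_k),d_k)$. Its two paths and heads then give probes satisfying (W1). Since $s$ satisfies these probes, (W2) holds.

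Conversely, (W2) gives a solution of $\varphi$ that satisfies both probes. By (W1) the probes have a conflict in $\psi$, so this solution has no extension. ∎

We now restate (W2) in terms of words. A *position* is a pair $(e,u)$ with $u$ a prefix of $w_e$. Its *depth* is $|w_e|-|u|$, and positions of depth 0 are *ends*. Its *head* is the constructor of the next step of $w_e$, or $c_e$ at the end. Put
$$\Lambda_e(u)=\{m\mid\ell_e\overset{u}{\Rightarrow}m\text{ in }\varphi\}.$$

The set $\Lambda_e(u)$, and the position itself, are *live* if the set contains a defined literal with head other than $\top$. If $\Lambda_e(ua)$ is non-empty then $(e,u)$ is live. So the live positions of a probe form an initial segment.

Positions $(e,\rho y)$ and $(e',\rho'y)$ are *linked* if $m\in\Lambda_e(\rho)$ and $\bar m\in\Lambda_{e'}(\rho')$ for some $m$. No position is linked to itself, because all literals in $\Lambda_e(\rho)$ have the same sign.

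A head bound can enter a conflict only with empty words, and two head bounds cannot conflict because $\varphi$ is satisfiable. Hence (W2) is equivalent to the following two conditions:

- **(C1)** every defined literal in $\Lambda_e(u)$ has head $\top$ or has the head of $(e,u)$;
- **(C2)** linked positions have the same head, and this head is a constructor.

Condition (C2) compares what comes just *after* two occurrences of $y$. The next lemma lets us compute this from $y$ itself. A *predictor* is a deterministic automaton over steps, with transition function $\delta$, two initial states $\sigma_1,\sigma_2$, and an output in $\Sigma$ at each state. Its *prediction* at $(e,u)$ is the output of $\delta(\sigma_e,u)$.

**Lemma 4.7.** Let $\varphi$ have $n$ literals. If there is a witness, then there is one in which $c_2\ne\top$ and some predictor with at most $2^{n+1}$ states correctly predicts every head other than $\top$.

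*Proof.* Choose a witness with $|w_1|+|w_2|$ minimal. Call a position *tied* if it is live or is linked to a position of greater depth.

*Every position of depth 1 is tied.* Let $w_e=ua$, and let $f$ be the constructor of $a$.

Suppose first that $z\ne\varepsilon$. Remove the last step of both words, and give probe $e$ the final head $\top$ and the other probe the final head $f$. Then (W1) still holds, so (W2) fails by minimality. Only the head of $(e,u)$ has changed, so this position is live or is linked to another remaining position. That position cannot be the other position of depth 1, for then the two original ends would be linked, and their heads clash. So it has greater depth.

Suppose now that $z=\varepsilon$. Then $\ell_e\overset{u}{\Rightarrow}k$ in $\psi$ for a literal $k$ with head $f$. The probes $(u,\top,\ell_e)$ and $(\varepsilon,f,d_{\bar k})$ satisfy (W1) and are shorter, so they fail (W2). Every solution of $\varphi$ satisfies the second probe, so by Lemma 4.4 the first has a conflict by itself. Hence $(e,u)$ is live or is linked to an earlier position of the same probe.

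*Sources.* Call a position *covered* unless it is an untied end. The last covered position of each probe, if it exists, is tied. If it is live, all covered positions of that probe are live.

Otherwise it has the form $(e,\rho y)$ and is linked to some $(e',\rho'y)$ of greater depth; fix one such link. As $\Lambda_e(\rho)\ne\emptyset$, the proper prefixes of $\rho$ are live. So every covered position of probe $e$ that is not live has the form $(e,\rho y')$, with $y'$ a prefix of $y$. Define its *source* to be $(e',\rho'y')$. The source has greater depth, so it is covered, and by (C2) it has the same head.

*The predictor.* Its states are pairs $(e,\Lambda)$, where $\Lambda$ is a set of literals. The output of $(e,\Lambda)$ is the head of some literal of $\Lambda$ headed by a constructor, and is arbitrary if there is none.

Assign the state $(e,\Lambda_e(u))$ to each live position. Assign to every other covered position the state of its source. This is well defined because sources are deeper. By (C1), the output of the assigned state is the head of the position.

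Let $\Lambda\cdot a=\{m\mid k\cdot a\sqsubseteq m\text{ for some }k\in\Lambda\}$. If this set is live, put $\delta((e,\Lambda),a)=(e,\Lambda\cdot a)$. Otherwise let $\delta((e,\Lambda),a)$ be the state assigned to the first covered position of probe $e$ that is not live, or any state if there is none.

If $(e,u)$ and $(e,ua)$ are covered, then $\delta$ takes the state of the first to the state of the second. For live $(e,u)$ this is the definition. Otherwise their sources are also consecutive and separated by $a$, and the claim follows by downward induction on depth. Take for $\sigma_e$ the state of $(e,\varepsilon)$, or any state if that position is not covered. All covered positions are then predicted correctly.

*The ends.* If both ends are tied, their heads are constructors and we are done. An untied end is not live. Since the two ends are not linked to each other, it is also not linked to anything. Its head can therefore be changed without affecting (W2).

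By symmetry, suppose that the first end is untied, and set $c_1=\top$. If the second end is also untied, set $c_2$ to its prediction. In either case $c_2$ is a constructor, which clashes with $\top$. ∎

### 4.4. Deciding entailment

For a word $x$, let $x_n$ denote its prefix of length $n$.

**Definition 4.8 [Safe run].** Fix a nondeterministic finite automaton with states $Q$ over an alphabet $A$, and a morphism $h$ from $A^*$ to a finite monoid $\mathbb M$. Fix also relations $G\subseteq Q\times\mathbb M\times Q$ and $G_b\subseteq Q\times Q$ for $b\in A$. A run $q_0\cdots q_N$ on $x$ is *safe* if:

- **(S1)** $(q_n,h(y),q_{n'})\in G$ whenever $n\ne n'$ and $y$ is a common suffix of $x_n$ and $x_{n'}$;
- **(S2)** $(q_n,q_{n'})\in G_b$ whenever $b\,x_n$ is a suffix of $x_{n'}$.

The proof of the following theorem occupies Section 5.

**Theorem 4.9.** It is decidable whether there is a safe accepting run.

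**Theorem 4.10.** For each of the three domains it is decidable, given $\Sigma$, $\varphi$ and $\psi$, whether $\varphi\models\exists\vec\beta.\psi$.

*Proof.* We decide whether there is a witness as in Lemma 4.7. There are finitely many choices for $\ell_1$, $\ell_2$, the literal $m$ of (W1), the predictor, and whether $c_1=\top$. Fix one choice.

Represent $(w_1,w_2)$ by $x=w_1^R\,\#\,w_2^R$, where $R$ denotes reversal. An index $d\le|w_1|$ of $x$ corresponds to the position of depth $d$ in the first probe. The index $|w_1|+1+d$ corresponds to the position of depth $d$ in the second.

The state of the automaton at $(e,u)$ records:

- $e$, and the last step of $u$ if there is one;
- $\Lambda_e(u)$, and the corresponding set for $\psi$;
- $\delta(\sigma_e,u)$;
- whether $u$ is shorter than, equal to, or longer than a guessed prefix $\pi_e$.

A finite automaton can guess these data and check them between adjacent indices. It also checks that the heads agree with the predictions, that (C1) holds, that $c_1$ and $c_2$ clash, and that $\pi_1,\pi_2$ lead to $m,\bar m$ in $\psi$. Three requirements remain. We enforce them by removing tuples from the full relations $G$ and $G_b$. Call two states *opposite* if the $\Lambda$-set of one contains the mirror of a literal in the $\Lambda$-set of the other.

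*Linked positions have equal predictions.* Let $h(v)$ be a zero element if $v$ contains $\#$, and the map $\delta(-,v^R)$ otherwise. A word $y$ follows two positions exactly when $y^R$ is a $\#$-free common suffix at their indices. Remove $(q,h(y^R),q')$ from $G$ when $q,q'$ are opposite and their predictor states give different outputs after $y$.

*If $c_1=\top$, the first end is not linked to anything.* In this case remove all opposite pairs from every $G_b$. Since $\#$ occurs only once, $b\,x_n$ can be a suffix of $x_{n'}$ only if $n\le|w_1|$. So the violations of (S2) introduced here are exactly the links of the first end. Together, these two requirements are equivalent to (C2).

*The words after $\pi_1$ and $\pi_2$ are equal.* Call a state *late* if $u$ is longer than $\pi_e$. Remove from $G_\#$ the pairs in which exactly one state is late, and the pairs of late states with different last steps. The pairs of indices tested by $G_\#$ are $(d,|w_1|+1+d)$, for those $d$ such that $w_1$ and $w_2$ share their last $d$ steps. By induction on $d$, all these tests succeed exactly when the two words agree backwards until they reach $\pi_1$ and $\pi_2$ together.

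Safe accepting runs thus correspond to witnesses with the chosen parameters, and Theorem 4.9 applies. ∎

In particular, entailment and subsumption are decidable for the completed session types of Example 4.2.

## 5. Shortening safe runs

### 5.1. Trees with data

Fix a finite set $A$ of directions, a finite set of colours, and a number $k$. A *data tree* is a finite rooted tree in which each node has at most one child in each direction. Each node also has a colour and $k$ *slots*, which hold arbitrary values. Write $v\prec_bv'$ if $v'$ lies in the subtree rooted at the $b$-child of $v$.

**Definition 5.1 [Embedding].** A *shape embedding* is an injective map on nodes that preserves colours and every relation $\prec_b$. It acts on slots by preserving their numbers. It is an *embedding* if it sends any two slots holding different values to slots holding different values.

Embeddings compose. A sequence of data trees is *bad* if no tree embeds in a later one.

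We use Kruskal's theorem [Kru60] in the following form. Label the nodes of an infinite sequence of such trees by vectors in $\mathbb N^k$. Then some tree has a shape embedding in a later one that decreases no coordinate of any label. This is the theorem for ordered trees, applied with Dickson's lemma to labels consisting of the colour, the set of directions of the children, and the vector.

To handle the values we use a leading-monomial argument of the kind introduced by Cohen [Coh67].

**Lemma 5.2.** Every bad sequence of data trees is finite.

*Proof.* Suppose that $T_0,T_1,\dots$ is bad. We may take the values to be rational numbers. For an assignment $\mathbf a$ of rationals to the slots of $T_j$, let $T_j[\mathbf a]$ be the resulting tree. Let $\mathbf d_j$ be the original assignment, and put
$$Z_j=\{\mathbf a\mid\text{none of }T_0,\dots,T_j\text{ embeds in }T_j[\mathbf a]\}.$$

Order the slots of a tree by the preorder traversal of its nodes, using a fixed order on directions, and then by slot number. Shape embeddings preserve this order. Take one indeterminate $\xi_s$ for each slot $s$, and order monomials lexicographically.

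Consider the product of the $\xi_s-\xi_{s'}$ over all pairs with $\mathbf d_j(s)\ne\mathbf d_j(s')$. It is non-zero at $\mathbf d_j$. It vanishes on $Z_j$, since wherever it is non-zero the identity embeds $T_j$ in $T_j[\mathbf a]$. Among the rational polynomials with these two properties, choose $p_j$ with least leading monomial.

Label each node of $T_j$ by the exponents of its slots in this monomial. Kruskal's theorem gives $i<j$ and a shape embedding $\theta:T_i\to T_j$ such that the leading monomial of the renamed polynomial $\theta(p_i)$ divides that of $p_j$.

If none of $T_0,\dots,T_i$ embeds in $T_j[\mathbf a]$, then $\mathbf a\circ\theta\in Z_i$, because $T_i[\mathbf a\circ\theta]$ embeds in $T_j[\mathbf a]$. So $\theta(p_i)$ vanishes on $Z_j$. As the sequence is bad, it also vanishes at $\mathbf d_j$.

Subtract from $p_j$ a multiple of $\theta(p_i)$ that cancels its leading term. The result vanishes on $Z_j$, is non-zero at $\mathbf d_j$, and has a smaller leading monomial. This contradicts the choice of $p_j$. ∎

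### 5.2. Cutting a run

Fix a safe accepting run on a word $x$ of length $N$, and a non-empty factor $z$ of $x$. The *cuts* of $z$ are the indices $c_1<\dots<c_M$ at which occurrences of $z$ end. Occurrences may overlap. The *context* of cut $i$ is $X_i=x_{c_i}$.

The cuts divide the run into *blocks* $0,\dots,M$, where block $i\ge1$ starts at $c_i$. Let $r_i$ be the word of block $i$. Put $e_0=r_0$, and $e_i=zr_i$ for $i\ge1$.

The word $z$ occurs in $e_0$ only as a suffix, and in $e_M$ only as a prefix. For $0<i<M$ it occurs in $e_i$ exactly twice, as a prefix and as a suffix. Looking at the last two occurrences of $z$ in a context, we obtain:

$(\dagger)$ If $0<i<M$ and $e_i$ is a suffix of $X_j$, then $j>1$ and $r_{j-1}=r_i$.

For $i\ne j$, the *profile* $P(i,j)$ is the disjoint union
$$\{h(y)\mid y\text{ is a common suffix of }X_i\text{ and }X_j\}\ \uplus\ \{b\in A\mid bX_i\text{ is a suffix of }X_j\}.$$

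**Definition 5.3 [Tree of a factor].** The nodes of $T(z)$ are the longest common suffixes of pairs $X_i,X_j$, including the contexts themselves. We put $u\prec_bu'$ when $bu$ is a suffix of $u'$. This is a compacted trie, with at most $2M$ nodes.

The colour of $u$ records the set of $h$-values of its suffixes, and whether $u$ is a context. The colour of $X_i$ also records:

- whether $i=1$ and whether $i=M$;
- the first and last states of block $i$;
- $h(r_i)$, and the set of $h$-values of the suffixes of $e_i$;
- $P(1,i+1)$, if $i<M$.

One slot of $X_i$ holds $r_i$. For each $\nu\in\mathbb M$, another holds the shortest suffix of $e_i$ with $h$-value $\nu$, if there is one. All remaining slots of the tree hold a dummy value.

The set of colours and the number of slots do not depend on the run or on $z$.

**Proposition 5.4.** If $z'$ has fewer cuts than $z$ and $T(z')$ embeds in $T(z)$, then there is a shorter safe accepting run.

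*Proof.* We use primes for the objects associated with $z'$. The embedding sends $X'_i$ to $X_{\theta(i)}$, for an injection $\theta$ with $\theta(1)=1$ and $\theta(M')=M$.

Concatenate the blocks $0,\theta(1),\dots,\theta(M')$ of $z$. The colours ensure that the states match, so this is an accepting run. It is shorter, because it omits a non-empty block. We use hats for its word and associated objects. Its cuts for $z$ are exactly the boundaries between its blocks, so $(\dagger)$ applies to it too. We prove that for $i\ne j$
$$\hat P(i,j)\subseteq P'(i,j)\subseteq P(\theta(i),\theta(j)).\tag{1}$$

*The second inclusion.* Letters are preserved because the embedding preserves $\prec_b$. Let $u$ be the longest common suffix of $X'_i$ and $X'_j$. Its image is a common suffix of $X_{\theta(i)}$ and $X_{\theta(j)}$, and has the colour of $u$. So monoid elements are preserved as well.

*The first inclusion.* The monoid part of a profile is symmetric, and the letter part is empty when $i>j$. So assume $i<j$, and use induction on $i$.

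Let $i=1$, so that $\hat X_1=X_1=e_0$. Both $\hat X_j$ and $X_{\theta(j-1)+1}$ end in $e_{\theta(j-1)}$. This word contains $z$ twice, so it is not a suffix of $e_0$. Any suffix that either context shares with $e_0$ is therefore a proper suffix of $e_{\theta(j-1)}$. Hence
$$\hat P(1,j)=P(1,\theta(j-1)+1)=P'(1,j),$$
where the last equality comes from the colours.

Let $i>1$, and put $p=\theta(i-1)$ and $p'=\theta(j-1)$. Then $\hat X_i$ ends in $e_p$ and $\hat X_j$ ends in $e_{p'}$. Let $y$ be a common suffix of these contexts. There are two cases.

- Suppose $y$ is a suffix of both $e_p$ and $e_{p'}$. Then the slots for $h(y)$ at $X_p$ and $X_{p'}$ hold the same word. By Definition 5.1, the corresponding slots at $X'_{i-1}$ and $X'_{j-1}$ hold equal values. The colours show that this value is not the dummy. It is therefore a common suffix of $X'_i$ and $X'_j$ with $h$-value $h(y)$.
- Otherwise one of $e_p,e_{p'}$ is a suffix of $y$. Then $r_p=r_{p'}$ by $(\dagger)$, and $y=y_0r_p$ for a common suffix $y_0$ of $\hat X_{i-1}$ and $\hat X_{j-1}$. By induction $h(y_0)\in P'(i-1,j-1)$. By Definition 5.1, $r'_{i-1}=r'_{j-1}$, and by the colours this word has $h$-value $h(r_p)$.

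In both cases $h(y)\in P'(i,j)$.

If $b\hat X_i$ is a suffix of $\hat X_j$, then $(\dagger)$ again gives $r_p=r_{p'}$, so $b\in\hat P(i-1,j-1)$. By induction $b\in P'(i-1,j-1)$. As $r'_{i-1}=r'_{j-1}$, we get $b\in P'(i,j)$. This proves (1).

*Safety.* Count each cut as part of the block it starts. Every index of the new run has an *origin* in the old run, at the same offset in the same block. An index has the state of its origin, and distinct indices have distinct origins.

The *local context* of an index is the whole preceding word if the index lies in block 0. Otherwise it is $z$ followed by the part of the block read so far. It is a suffix of the preceding word both at the index and at its origin.

Let $y$ be a common suffix at distinct indices $n,n'$ of the new run.

Suppose that $y$ does not contain $z$. Then $y$ is a suffix of both local contexts, so (S1) follows from (S1) at the origins. Suppose moreover that $y=\hat x_n$ and that $by$ is a suffix of $\hat x_{n'}$. Then $n$ lies in block 0. The local context of $n'$ either contains $z$ or is all of $\hat x_{n'}$, so it has $by$ as a suffix. Thus (S2) also follows from the old run.

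Suppose that $y$ contains $z$. Write $y=y_0u$, where $y_0$ ends at the last occurrence of $z$. Then $\hat x_n=\hat X_iu$ and $\hat x_{n'}=\hat X_ju$ for some $i\ne j$, and the words preceding the origins are $X_{\theta(i)}u$ and $X_{\theta(j)}u$. By (1) these have a common suffix with $h$-value $h(y_0)h(u)=h(y)$, which gives (S1). If $b\hat x_n$ is a suffix of $\hat x_{n'}$, then $b\in\hat P(i,j)$, and (1) gives (S2). ∎

### 5.3. A computable bound

*Proof of Theorem 4.9.* Consider the bad sequences $T_0,\dots,T_t$ in which $T_s$ has at most $2(|A|+1)^s$ nodes, with the colours and slots of Definition 5.3. Only the equalities among the values within each tree matter. So there are finitely many possibilities for each $T_s$, and embeddability is decidable. By Lemma 5.2 and König's lemma there are finitely many such sequences. Exhaustive search therefore computes the greatest possible value $L$ of $t$.

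Take a shortest safe accepting run, of length $N>0$. Some letter has at least $N/|A|$ cuts. If a factor $z$ has $M\ge2$ cuts, at least $M-1$ of them are followed by a letter. So some factor $za$ has at least $(M-1)/|A|$ cuts, and at most $M$.

Starting from that letter, extend it in this way until only one cut remains. Keep one factor for each number of cuts met, and list these numbers in increasing order:
$$1=M_0<M_1<\dots<M_t .$$
Then $M_{s+1}\le|A|M_s+1$, so $M_s\le(|A|+1)^s$.

By Proposition 5.4 the trees of these factors form a bad sequence, so $t\le L$. Hence
$$N\le|A|\,M_t\le|A|(|A|+1)^L .$$
It suffices to inspect all runs up to this length. ∎

## 6. Conclusion

The behavioural preorder of [BH16] is decidable on closed contracts, but the situation changes when contracts have unknown parts. We have shown that:

- over session types, and so over higher-order contracts, entailment is undecidable and satisfiability has no primitive recursive algorithm;
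- with $\bot$ and $\top$, entailment and subsumption are decidable for every finite signature of pairwise incomparable constructors.

The first result also shows that the second does not extend to every order that relates types of different shapes.

### 6.1. Related work

**Session subtyping:** Subtyping between closed types is known to be undecidable in richer settings, including asynchronous communication [BCZ17] and nested polymorphic recursion [DDMP21]. Section 3 keeps the types and the order of [GH05, BH16]. Gay [Gay08] treats bounded polymorphism by inference rules, whereas entailment quantifies over all solutions.

**Subtype entailment:** The problem comes from Pottier [Pot96] and from Trifonov and Smith [TS96]. Henglein and Rehof [HR98] proved the non-structural version PSPACE-hard. Its formulation for one binary constructor is Problem 16 of the TLCA list. The full first-order theory is undecidable [SANPT02].

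Niehren and Priesnitz [NP03] characterised entailment for one covariant constructor by the universality of restricted cap expressions. Our use of paths, automata on bounds and repeated factors follows their approach. Kazana [Kaz26] reports a universality test for these expressions due to Sato, and reduces unrestricted cap expressions to restricted ones. We claim no priority for that case.

Cap expressions constrain the reoccurrences of suffixes of a word, which corresponds after reversal to (S2). Clashes between constructors require (S1), which constrains every repeated factor. This is why we need Lemma 4.7, and embeddings that preserve differences between all pairs of slots.

**Combinatorial tools:** Cutting a word at the occurrences of a factor is the decomposition into return words [Dur98]. Combining a well-quasi-order with leading monomials goes back to Cohen [Coh67]. The method was developed in general by Sam and Snowden [SS17], and applied to trees by Barter [Bar15].

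### 6.2. Future work

The bound in Section 5.3 is enormous, and the complexity of entailment in the lattice remains open. We also do not know whether satisfiability over session types is decidable. The proof of Theorem 3.3 uses delegation to force branching over an alphabet, so it leaves open entailment between first-order session types.

## Appendix A. Constructing solutions

We prove Lemma 4.4. The construction follows the solutions of minimal shape in [PWO97].

*Necessity.* Let $s$ be a solution. Then $\ell\sqsubseteq m$ implies $s(\ell)\le s(m)$. By induction on $\pi$, if $t\le s(\ell)$ and $\ell\overset{\pi}{\Rightarrow}m$, then $t\cdot\pi\le s(m)$ whenever $t\cdot\pi$ is defined. If $s$ satisfied both bounds of a conflict, we would have $t\cdot\pi\le s(m)\le\overline{t'\cdot\pi'}$. This excludes a clash after $y$.

*Sufficiency.* Suppose that $B$ has no conflict. An *item* is a type or a defined literal. Let $\mathrm{Low}(\ell)$ consist of:

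- the defined literals $m\sqsubseteq\ell$;
- the types $t\cdot\pi$ such that $(t,k)$ is in $B$ or is a head bound, and $k\overset{\pi}{\Rightarrow}\ell$.

For a set $X$ of items, let $X\cdot a$ consist of the types $t\cdot a$ with $t\in X$, and of the members of $\mathrm{Low}(m\cdot a)$ for literals $m\in X$. Undefined expressions are ignored. By the definitions of $\sqsubseteq$ and $\Rightarrow$, the map $\mathrm{Low}$ is monotone, and
$$\mathrm{Low}(m)\cdot a=\mathrm{Low}(m\cdot a)\quad\text{whenever }m\cdot a\text{ is defined.}\tag{2}$$

Two items are *opposed* if they belong to $\mathrm{Low}(k)$ and $\mathrm{Low}(\bar k)$ for some $k$, or if they are types $t,t'$ with $t\le\overline{t'}$. As there is no conflict, for two types the first condition implies the second. The heads of opposed items do not clash, since a literal with head other than $\bot$ can be replaced by the type of its head bound.

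Sets $X,Y$ are opposed if each member of $X$ is opposed to each member of $Y$. In that case $X\cdot a$ and $Y\cdot a$ are also opposed. This is clear for the successors of two types. If one item is a literal $m$, the other lies in $\mathrm{Low}(\bar m)$, and (2) applies.

For opposed sets define a type $\tau(X,Y)$ corecursively:

- if all heads in $X$ are $\bot$, it is $\bot$;
- otherwise, if all heads in $Y$ are $\bot$, it is $\top$;
- otherwise the heads other than $\bot$ in $X\cup Y$ all equal one constructor $f$, which is its head.

In the last case, its child at $a=(f,i)$ is $\tau(X\cdot a,Y\cdot a)$ if $a$ is covariant, and $\tau(Y\cdot a,X\cdot a)$ if $a$ is contravariant. Checking the three cases gives, by coinduction:

1. if $X\subseteq X'$ and $Y\supseteq Y'$, with both pairs opposed, then $\tau(X,Y)\le\tau(X',Y')$;
2. $t\le\tau(X,Y)$ for each type $t\in X$, and $\tau(X,Y)\le\bar t$ for each type $t\in Y$.

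Put $s(\alpha)=\tau(\mathrm{Low}(\alpha),\mathrm{Low}(\bar\alpha))$. The first property gives the inequalities of $\varphi$, and the second gives the bounds in $B$. If $\alpha$ is defined, then $\alpha\in\mathrm{Low}(\alpha)$ and $\bar\alpha\in\mathrm{Low}(\bar\alpha)$. So $s(\alpha)$ has the required head, and equation (2) gives the required children. Thus $s$ is a solution.

*Regular types.* If the types in $B$ are regular, only finitely many items occur, so $s$ is regular.

*Finite types.* Suppose that the types in $B$ and in the head bounds have height at most $H$, and that $\varphi$ has a finite solution $s_0$. Let $s(\alpha)\cdot w$ be headed by a constructor, where $w=w'w''$ and $|w''|=H+1$. Then $\mathrm{Low}(\alpha)\cdot w$ and $\mathrm{Low}(\bar\alpha)\cdot w$ are non-empty.

A type has no descendants after $H+1$ steps, and literals descend only from literals. So for every prefix $u$ of $w'$, both $\mathrm{Low}(\alpha)\cdot u$ and $\mathrm{Low}(\bar\alpha)\cdot u$ contain a literal headed by the constructor of the next step.

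By induction on $u$, the type $s_0(\alpha)\cdot u$ is defined. It lies above $s_0(m)$ for each literal $m$ in the first set, and below $\overline{s_0(m)}$ for each literal $m$ in the second, so it has the head needed for the next step. Hence $|w'|$ is at most the height of $s_0(\alpha)$, and $s(\alpha)$ is finite.

*Satisfiability.* Take $B=\emptyset$. A conflict then involves only head bounds and empty words, so its existence is decidable. If there is none, $s$ is a computable regular solution. By the preceding argument, $\varphi$ has a finite solution exactly when $s$ is finite. ∎
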